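\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\Tan}{T^{(2)}_{\rm an}}
\newcommand{\Ttop}{T^{(2)}_{\rm top}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Rel}{Rel}

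\begin{document}
\title{$L^2$-torsion of manifolds of finite volume\\ and of measure equivalent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a complete Riemannian manifold of finite volume and finite homotopy type, with sofic fundamental group and with universal covering of bounded geometry. We prove that its analytic and topological $L^2$-torsion coincide. Nothing further is assumed about the ends. In particular the $L^2$-torsion of every locally symmetric space of noncompact type and finite volume is proportional to the volume. It is nonzero for the torsion-free subgroups of finite index in $SL_3(\Z)$.

The same method shows that $L^2$-torsion scales with the index under an arbitrary measure equivalence, provided the measure-theoretic determinant conjecture holds for one of the groups. L\"uck, Sauer and Wegner had conjectured this scaling and proved it, under the same proviso, for uniform measure equivalence.\\[2mm]
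AMS classification: 58J52, 37A20, 22E40
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper compares analytic with topological $L^2$-torsion for complete Riemannian manifolds of finite volume.

\begin{notation}\label{not}
Let $M$ be a connected complete Riemannian manifold of dimension $m$ and finite volume, without boundary. Let $X\to M$ be a normal covering with group $\Gamma$. We assume that $X$ has \emph{bounded geometry}: its injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded. All $L^2$-invariants of $M$ refer to this covering. Torsion is normalized as in \cite{Lu}, so it is half the torsion of \cite{LS}.
\end{notation}

The two torsions are defined in Section \ref{review}. If $M$ is $L^2$-acyclic, then $\Ttop(M)$ is the ordinary $L^2$-torsion of a finite complex homotopy equivalent to $M$. Otherwise it includes the usual correction by harmonic forms. Our main theorem reads as follows.

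\begin{theorem}\label{main}
Suppose that $\Gamma$ is sofic and that $M$ has the homotopy type of a finite complex. Then $M$ is of determinant class and
\[ \Tan(M)=\Ttop(M). \]
\end{theorem}

For closed manifolds this equality is due to Burghelea, Friedlander, Kappeler and McDonald \cite{BFKM}. L\"uck and Schick \cite{LS} proved it for hyperbolic manifolds of finite volume, using the explicit form of the cusps. Wa{\ss}ermann \cite{Wa} extended their result in odd dimensions to coefficients in representations of the isometry group. The setting of Notation \ref{not} is the one in which Cheeger and Gromov \cite{CG1} treated $L^2$-Betti numbers.

The main theorem of \cite{LS} is a limit formula for the manifolds obtained by cutting off the cusps. It is a special case of the following consequence of Theorem \ref{main}.

\begin{theorem}\label{exhaust}
In the situation of Theorem \ref{main}, let $X$ be the universal covering and let $M$ be $L^2$-acyclic. Let $M_R$ be an exhaustion of $M$ by compact submanifolds whose inclusions are homotopy equivalences. Suppose that the preimages of the $\partial M_R$ in $X$ have geodesic collars of a fixed width, and that their second fundamental forms and all their derivatives are bounded independently of $R$. Then, with absolute boundary conditions,
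\[ \lim_{R\to\infty}\Tan(M_R)=\Tan(M). \]
\end{theorem}

For a symmetric space $X=G/K$ of noncompact type, let $\delta(X)$ be the difference of the complex ranks of $G$ and $K$.

\begin{theorem}\label{locsym}
There is a constant $C_X$ such that every manifold $M=\Gamma\backslash X$ of finite volume satisfies
\[ \Ttop(M)=C_X\cdot\vol(M). \]
It is nonzero exactly if $\delta(X)=1$. If $\delta(X)>0$, the left side is the $L^2$-torsion $\rho^{(2)}(\Gamma)$ of the group $\Gamma$.
\end{theorem}

The constant is the one computed by Olbrich \cite{Ol}, who treated compact quotients. For nonuniform lattices in higher rank, Kammeyer \cite{Ka} proved that $\rho^{(2)}(\Gamma)=0$ if $\delta(X)$ is positive and even. Theorem \ref{locsym} covers the remaining cases. For example, torsion-free subgroups of finite index in $SL_3(\Z)$ and $SL_4(\Z)$ have nonzero $L^2$-torsion.

Lattices in the same Lie group are measure equivalent. L\"uck, Sauer and Wegner \cite[Conjecture 1.2]{LSW} conjectured that $L^2$-torsion is proportional under every measure equivalence. They proved this for \emph{uniform} measure equivalence, assuming their measure-theoretic determinant conjecture (MDC, recalled in Section \ref{matrices}). The algebraic part of our proof removes the uniformity, and no integrability condition takes its place.

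\begin{theorem}\label{ME}
Let $G$ and $H$ be groups with finite classifying spaces, and let $G$ be $L^2$-acyclic. Suppose that they have essentially free probability measure preserving actions which are weakly orbit equivalent with index $c$, and that the action of $G$ satisfies MDC. Then
\[ \rho^{(2)}(G)=c\cdot\rho^{(2)}(H). \]
In particular this holds if $G$ and $H$ are measure equivalent with index $c$ and all free actions of $G$ satisfy MDC.
\end{theorem}

\begin{corollary}\label{three}
Let $M$ and $N$ be hyperbolic $3$-manifolds of finite volume. Every measure coupling of $\pi_1(M)$ with $\pi_1(N)$ has index $\vol(M)/\vol(N)$. The orbit relation of a free ergodic probability measure preserving action of $\pi_1(M)$ has trivial fundamental group.
\end{corollary}

\begin{remark}
Soficity is used in Theorem \ref{main} only to provide one free action of $\Gamma$ which satisfies MDC. We do not prove Theorems \ref{main} and \ref{ME} without a determinant hypothesis. Even for closed $M$, the first contains the homotopy invariance of $L^2$-torsion, and a counterexample to the determinant conjecture for general groups has been announced \cite{OAI}. We also do not treat twisted coefficients.
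\end{remark}

The sections are the following.\\[3mm]
\begin{tabular}{ll}
\ref{review}. & Review of $L^2$-torsion and plan of the proof\\
\ref{matrices}. & Integral matrices over an equivalence relation\\
\ref{complexes}. & Pointwise equivalences of chain complexes\\
\ref{nerves}. & Nerves and relative torsion\\
\ref{closed}. & Approximation by closed manifolds
\end{tabular}

\section{Review of $L^2$-torsion and plan of the proof}\label{review}

Here we collect the facts we need, explain the argument, and deduce Theorems \ref{exhaust} and \ref{locsym} from Theorem \ref{main}. The results quoted from \cite[Chapter 3]{Lu} hold over any finite von Neumann algebra, with the same proofs.

Let $f:U\to V$ be a morphism of finite-dimensional Hilbert modules. Write $\rk f=\dim\overline{\im f}$, and let $s_t(f)$ be the decreasing singular value function \cite{FK}. Composition with contractions does not increase $s_t$. The Fuglede--Kadison determinant ignores the kernel:
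\[ \ln\det f=\int_0^{\rk f}\ln s_t(f)\,dt . \]
A \emph{weak isomorphism} is an injective morphism with dense image. For morphisms $g_1,\dots,g_n$ defined on $U$ we put
\begin{equation}\label{flag}
K_0=U,\qquad K_i=K_{i-1}\cap\ker g_i,\qquad [g_1,\dots,g_n]=\prod_{i=1}^n\det(g_i|K_{i-1}).
\end{equation}

\begin{lemma}\label{det}
\begin{enumerate}
\item If $g$ is injective, then $\det(gf)=\det(f)\det(g|\overline{\im f})$.
\item A block triangular morphism whose diagonal blocks are weak isomorphisms is a weak isomorphism. Its determinant is the product of theirs.
\item If $f$ is injective, then $\det(f|U')\to\det f$ as the codimension of $U'\subset U$ tends to zero.
\item If $f_k\to f$ in norm and all these are injective, then $\limsup\det f_k\le\det f$.
\item If $g=(g_1,\dots,g_n)$ is injective, then $[g_1,\dots,g_n]\le\det g$.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1 and 2 see \cite[Theorem 3.14]{Lu}. Assertion 3 follows from
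\[ \det f\cdot\max(1,\|f\|)^{-\operatorname{codim}U'}\le\det(f|U')\le\exp\int_0^{\dim U'}\ln s_t(f)\,dt, \]
where the first inequality uses 2. Assertion 4 follows from $\det f=\inf_{\epsilon>0}\det(f^*f+\epsilon)^{1/2}$. For 5, compose $g$ with the projection onto $\bigoplus\overline{g_iK_{i-1}}$ and apply 2 to the decomposition $U=\bigoplus(K_{i-1}\ominus K_i)$.
\end{proof}

A finite-dimensional Hilbert cochain complex is of \emph{determinant class} if all $\det d^p$ are positive. This property is a homotopy invariant. The torsion of such a complex is
\[ T(C)=\sum_p(-1)^p\ln\det d^p, \]
and the torsion of a chain complex is that of its dual. We use two cases of the sum formula \cite[Theorem 3.35]{Lu}, for complexes of determinant class. First, $T$ is additive in short exact sequences of weakly acyclic complexes which split orthogonally in each degree. Second, if the cone of a cochain map $f:C\to D$ is weakly acyclic and of determinant class, then the maps $H^p(f)$ on reduced cohomology are weak isomorphisms of positive determinant, and
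\begin{equation}\label{sum}
T(\cone f)=T(C)-T(D)+\sum_p(-1)^p\ln\det H^p(f).
\end{equation}

Let $\Delta_p$ be the Laplacian on $p$-forms on $X$. By bounded geometry and finite propagation speed \cite{CGT}, we have for $0<t\le1$
\begin{equation}\label{heat}
\tr e^{-t\Delta_p}(x,x)=\sum_{i=0}^m\alpha_{p,i}(x)\,t^{(i-m)/2}+O(t^{1/2}).
\end{equation}
The $\alpha_{p,i}$ are locally computed from the metric. They and the error term are bounded in terms of the bounds on the geometry of $X$.

\begin{definition}\label{torsions}
Put $\theta_p(t)=\int_M\tr e^{-t\Delta_p}(x,x)\,dx-\dim_\Gamma\ker\Delta_p$. We call $M$ of \emph{determinant class} if the last integral below converges for all $p$, and then define
\[ \Tan(M)=\frac12\sum_p(-1)^pp\left(\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^1t^{s-1}\theta_p(t)\,dt+\int_1^\infty\theta_p(t)\,\frac{dt}t\right). \]
Let $j:K\to M$ be a homotopy equivalence from a finite simplicial complex, smooth on each simplex, and let $\widetilde K$ be the induced covering. Integration over simplices defines maps $I^p:\ker\Delta_p\to H^p_{(2)}(\widetilde K)$. Put
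\[ \Ttop(M)=T\big(C^*_{(2)}(\widetilde K)\big)-\sum_p(-1)^p\ln\det I^p . \]
\end{definition}

This is the definition used for closed manifolds in \cite[Chapter 3]{Lu}. It is invariant under subdivision of $K$. We will show that the $I^p$ are weak isomorphisms of positive determinant, and that Theorem \ref{main} holds for every choice of $K$. The analytic input is the following result.

\begin{theorem}[{\cite{BFKM,Zh}, \cite[Theorem 3.149]{Lu}}]\label{CM}
If $M$ is closed and of determinant class, and $K$ is a smooth triangulation, then $\Tan(M)=\Ttop(M)$.
\end{theorem}

Our plan is as follows. Since $M$ collapses at infinity, $X$ has in general no $\Gamma$-invariant triangulation of bounded geometry. We use the nerve of an invariant random cover instead. Its chain complex has finite von Neumann dimension and is homotopy equivalent to that of $\widetilde K$. However, we have no bounds on the homotopy inverse. Sections \ref{matrices} and \ref{complexes} show that none are needed. The difference $\Tan-\Ttop$ then becomes an expression which involves only operators with a spectral gap (Section \ref{nerves}). Such an expression is continuous when two copies of $M$ are approximated by closed manifolds (Section \ref{closed}). For these it vanishes by Theorem \ref{CM}.

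\begin{proof}[Proof of Theorem \ref{exhaust}]
Deform the metric of $M_R$ inside the collar to one which is a product near the boundary. This can be done with all derivatives of the family bounded independently of $R$. By the anomaly formula \cite[Section 7]{LS}, the derivative of $\Tan(M_R)$ along the family is the integral over $\partial M_R$ of a local heat coefficient. So the total change is $O(\vol\partial M_R)$. This tends to zero, because the collars have fixed width and leave every compact set.

For a metric which is a product near the boundary, the two torsions of $M_R$ differ by a multiple of $\chi(\partial M_R)$ \cite{BFK1}. This number vanishes if $m$ is even, and equals $2\chi(M_R)=0$ if $m$ is odd. Finally apply Theorem \ref{main} with a triangulation of $M_R$ as $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{locsym}]
The manifold $M$ is the interior of a compact manifold \cite{BGS}. The group $\Gamma$ is finitely generated and linear, hence residually finite, hence sofic. As $X$ is homogeneous, $\Tan(M)/\vol(M)$ depends only on $X$. By \cite{Ol} it is nonzero exactly for $\delta(X)=1$, and $X$ has no harmonic $L^2$-forms if $\delta(X)>0$. Now apply Theorem \ref{main}.
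\end{proof}

\section{Integral matrices over an equivalence relation}\label{matrices}

The aim of this section is a version of Jacobi's identity for complementary minors, for matrices which need not be bounded. Let $\cR$ be a countable measure preserving Borel equivalence relation on a standard probability space $(\Omega,\mu)$. We ignore null sets. All choices from countable sets are made measurably, using the Lusin--Novikov theorem.

\begin{definition}
A \emph{basis} is a standard Borel space $B$ with a countable-to-one Borel map $\pi:B\to\Omega$ such that $|B|<\infty$, where $|S|=\int\#(S\cap\pi^{-1}\omega)\,d\mu(\omega)$. For an $\cR$-class $O$ put $B_O=\pi^{-1}O$.

A \emph{matrix} $f:B\to B'$ is a Borel family of matrices $f_O$ with columns indexed by $B_O$ and rows indexed by $B'_O$. It is \emph{integral} if its entries are integers and each column has finite support, so that $f_O$ is a homomorphism $\Z[B_O]\to\Z[B'_O]$. It is \emph{bounded} if the $f_O$ are operators $\ell^2(B_O)\to\ell^2(B'_O)$ of essentially bounded norm.
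\end{definition}

Bounded matrices are the morphisms $\ell^2B\to\ell^2B'$ of Hilbert modules over the von Neumann algebra of $\cR$. The trace is $\int_Bf(b,b)\,db$, and $\dim\ell^2B=|B|$. We write $\|f\|_2^2$ for the trace of $f^*f$, and $p_S$ for the projection onto $\ell^2S$. A bounded matrix with integer entries has boundedly many nonzero entries in each row and column, so it and its adjoint are integral.

The relation $\cR$ \emph{satisfies MDC} \cite{LSW} if
\begin{equation}\label{mdc}
\det f\ge1\quad\text{for every bounded integral matrix }f
\end{equation}
between bases of the form $\Omega\times\{1,\dots,n\}$. \emph{We assume this in Sections \ref{matrices} and \ref{complexes}.} Then \eqref{mdc} holds for all bases. Indeed, embed them in $\Omega\times\N$ and let $f_n$ be the compression to the first $n$ levels. We have $s_t(f_n)\le s_t(f)$ and $\rk f_n\uparrow\rk f$, so $\det f\ge\limsup\det f_n$.

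Elek and Lippner \cite{EL} proved MDC for Bernoulli shifts of sofic groups and for all free actions of free groups.

\begin{lemma}\label{trunc}
Let $f:B\to B'$ and $g:B'\to B''$ be integral. There are Borel sets $B_k\uparrow B$ such that $f$ is bounded on $B_k$, and the columns of $f|B_k$ are supported in a set on which $g$ is bounded.
\end{lemma}
\begin{proof}
Cover the support of $f$ by the graphs of partial Borel injections $\gamma_1,\gamma_2,\dots$. Consider the columns which are supported on $\gamma_1,\dots,\gamma_k$ and have entries of size at most $k$. On these $f$ has norm at most $k^2$. Define sets $B'_k$ for $g$ in the same way, and keep only those columns of $f$ which are supported in $B'_k$. Since columns are finite, the resulting sets exhaust $B$.
\end{proof}

Next we strengthen \eqref{mdc}. We need a measurable way of selecting almost independent rows. The partition argument in the proof goes back to Popa \cite{Po}.

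\begin{lemma}\label{rows}
Let $g:U\to\ell^2B$ be a morphism and $0<\epsilon<1$. There is a Borel set $S\subset B$ with $\rk(p_Sg)=\rk g\ge(1-\epsilon)|S|$.
\end{lemma}
\begin{proof}
The condition $\rk(p_Sg)\ge(1-\epsilon)|S|$ passes to increasing unions. Choose $S$ maximal with this property, modulo null sets. Let $h$ be the restriction of $g$ to $\ker(p_Sg)$. We must show $h=0$.

Otherwise the diagonal part $e$ of $hh^*$ is at least some $c>0$ on a set $S_0$ of positive measure, which is disjoint from $S$. For a finite partition of $S_0$ into sets $S_1,\dots,S_n$, consider $a=\sum p_{S_i}hh^*p_{S_i}$ on $\ell^2S_0$. Along a refining sequence of partitions which separates points, $\|a-ep_{S_0}\|_2\to0$ by dominated convergence. Moreover
\[ c^2\sum_{i\ge1}\big(|S_i|-\rk(p_{S_i}h)\big)=c^2\dim\ker a\le\|a-ep_{S_0}\|_2^2 . \]
So for a fine partition some $S_i$ of positive measure has $\rk(p_{S_i}h)\ge(1-\epsilon)|S_i|$. Since $\rk(p_{S\cup S_i}g)=\rk(p_Sg)+\rk(p_{S_i}h)$, this contradicts maximality.
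\end{proof}

\begin{proposition}\label{flagineq}
Bounded integral matrices $g_i:B\to B_i$ satisfy $[g_1,\dots,g_n]\ge1$.
\end{proposition}
\begin{proof}
With $K_i$ as in \eqref{flag}, put $U_i=K_{i-1}\ominus K_i$ and $U=\bigoplus U_i=K_n^\perp$. Choose $S_i$ by applying Lemma \ref{rows} to $g_i|K_{i-1}$. Then $p_{S_i}g_i$ and $g_i$ have the same kernel on $K_{i-1}$. So the bounded integral matrix $g'=(p_{S_i}g_i)_i$ has kernel $K_n$.

Let $N\ge1$. We obtain $g'$ from $(N^{-i}g_i)_i$ by composing with the contraction $\bigoplus p_{S_i}$, and then with the operator $\bigoplus N^i$ on $\bigoplus\ell^2S_i$, whose singular values are at least $1$. Hence
\[ 1\le\det g'\le N^{\sum i|S_i|}\det\big((N^{-i}g_i)_i|U\big). \]
As $\epsilon\to0$ we may replace $|S_i|$ by $\dim U_i$. The right side is then the determinant of the injective operator on $U$ with blocks $N^{j-i}g_i|U_j$. These blocks vanish for $j>i$. So for $N\to\infty$ the operator converges in norm to $\bigoplus g_i|U_i$. Apply Lemma \ref{det}.4.
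\end{proof}

\begin{lemma}\label{exchange}
Let $\phi:H_1\to H$ and $b:H_2\to H$ be morphisms, with $b$ injective. Let $\Pi$ be the projection onto $(\im b)^\perp$, and let $L$ be the kernel of $\phi+b:H_1\oplus H_2\to H$. Then $\pr:L\to H_1$ is injective, $\dim L\ge\dim H_1-\rk\Pi$, and
\[ \det(\phi+b)\det(\pr)=\det(b)\det(\Pi\phi). \]
\end{lemma}
\begin{proof}
Put $H_0=\ker\Pi\phi\subset H_1$, and consider
\[ H_1\oplus H_2\to\overline{\im(\phi+b)}\oplus H_0,\qquad(x,y)\mapsto(\phi x+by,\ \pr_{H_0}x). \]
For the decomposition $H_2\oplus(H_1\ominus H_0)\oplus H_0$ of the source it is triangular, with the weak isomorphisms $b$, $\Pi\phi$, $1$ on the diagonal. For the decomposition $L\oplus L^\perp$ it is triangular with diagonal blocks $\pr:L\to H_0$ and $(\phi+b)|L^\perp$. The latter is a weak isomorphism. Counting dimensions gives $\dim L=\dim H_0$, so the injective map $\pr:L\to H_0$ is one too. Apply Lemma \ref{det}.2 twice.
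\end{proof}

\begin{definition}
A \emph{triangular matrix} is an integral matrix $A$ with a finite block decomposition such that $A_{ij}=0$ for $j>i$ and each $A_{ii}$ is a bounded weak isomorphism. The other blocks may be unbounded. Put $\ell(A)=\sum_i\ln\det A_{ii}$.
\end{definition}

\begin{proposition}\label{jacobi}
Let $Y:U\sqcup U'\to V\sqcup V'$ be an integral matrix with an integral inverse. Suppose that the block $A:U\to V$ of $Y$ and the block $A':V'\to U'$ of $Y^{-1}$ are triangular. Then $\ell(A)=\ell(A')$.
\end{proposition}
\begin{proof}
By symmetry it suffices to show $\ell(A)\le\ell(A')$. Let $A$ have $r$ diagonal blocks and $A'$ have $n$. Write $Y^{-1}(v,v')=(u,e)$, and regard the components $u_i$, $v_i$ and $e_j$ as linear functions of $(v,v')$. Thus
\[ e_j=f_jv+\sum_{l\le j}A'_{jl}v'_l \]
with integral matrices $f_j$. Choose $E_k\uparrow V\sqcup V'$ by applying Lemma \ref{trunc} to $Y^{-1}$ and $Y$. On $\ell^2E_k$ the $u_i$ and $e_j$ are bounded, and $e=0$ implies $v=Au$. In particular, on $\ell^2E_k$,
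\begin{equation}\label{implic}
e=0\ \text{ and }\ u_1=\dots=u_{i-1}=0\quad\Longrightarrow\quad v_i=A_{ii}u_i .
\end{equation}

Fix $\epsilon>0$. Choose $P_0=V\cap E_{k_0}$ with $|V\setminus P_0|<\epsilon$. We will choose $P_j=V'_j\cap E_{k_j}$ for $j=1,\dots,n$ one after the other. Let $L_j\subset\ell^2(P_0\sqcup\dots\sqcup P_j)$ be defined by $e_1=\dots=e_j=0$. Put
\[ \Theta_j=[e_1,\dots,e_j,v]=[e_1,\dots,e_j]\cdot\det(v|L_j). \]
This does not change if further variables $v'_l$ with $l>j$ are added. We have $\Theta_0=1$, and $\Theta_j\ge1$ by Proposition \ref{flagineq}.

Suppose that $P_0,\dots,P_{j-1}$ are chosen and that $v$ is injective on $L_{j-1}$. On $L_{j-1}\oplus\ell^2P_j$ we have $e_j=\phi+b$. Here $b=A'_{jj}|\ell^2P_j$, and the bounded operator $\phi$ on $L_{j-1}$ \emph{does not depend on $k_j$}. By Lemma \ref{exchange}, $v$ is injective on $L_j$, and together with Lemma \ref{det}.1 we get
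\[ \Theta_j=[e_1,\dots,e_{j-1}]\cdot\det(b)\cdot\det(\Pi\phi)\cdot\det\big(v|\overline{\pr L_j}\big). \]
Let $k_j\to\infty$. Then $\rk\Pi=|V'_j\setminus P_j|\to0$, so $\limsup\det(\Pi\phi)\le1$. By Lemma \ref{det}.3, $\det b\to\det A'_{jj}$ and the last factor tends to $\det(v|L_{j-1})$. So we can choose $k_j$ with
\[ \ln\Theta_j\le\ln\Theta_{j-1}+\ln\det A'_{jj}+\epsilon,\qquad\dim L_j\ge\dim L_{j-1}-\epsilon . \]
After $n$ steps,
\begin{equation}\label{upper}
\ln\Theta_n\le\ell(A')+n\epsilon,\qquad\dim L_n\ge|V|-(n+1)\epsilon .
\end{equation}

Now let $Q_i\subset L_n$ be defined by $u_1=\dots=u_i=0$. By \eqref{implic} it is also defined by $v_1=\dots=v_i=0$. In particular $Q_r=0$. The submodules $Z_i=\overline{u_iQ_{i-1}}\subset\ell^2U_i$ have total dimension $\dim L_n$. Since $|U|=|V|$, each has codimension at most $(n+1)\epsilon$. Using Lemma \ref{det}.5, then \eqref{implic} with Lemma \ref{det}.1, and then Proposition \ref{flagineq}, we find
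\begin{align*}
\Theta_n&\ge[e_1,\dots,e_n,v_1,\dots,v_r]\\
&=[e_1,\dots,e_n,u_1,\dots,u_r]\cdot\prod_i\det(A_{ii}|Z_i)\ \ge\ \prod_i\det(A_{ii}|Z_i).
\end{align*}
By Lemma \ref{det}.3 the last product tends to $e^{\ell(A)}$ as $\epsilon\to0$. Compare with \eqref{upper}.
\end{proof}

\section{Pointwise equivalences of chain complexes}\label{complexes}

We now prove the invariance property behind both Theorem \ref{main} and Theorem \ref{ME}.

An \emph{integral complex} $C$ is a chain complex of finite length made of bases and integral matrices. It gives a complex $C_O$ of free abelian groups for each class $O$. It is \emph{pointwise exact} if the $C_O$ are exact. An integral chain map is a \emph{pointwise equivalence} if its cone is pointwise exact. If the differentials of $C$ are bounded, then $C$ defines a Hilbert chain complex, which is of determinant class by \eqref{mdc}.

\begin{theorem}\label{pointwise}
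Let $C$ and $D$ be bounded integral complexes.
\begin{enumerate}
\item If both are weakly acyclic and there is a pointwise equivalence $f:C\to D$, then $T(C)=T(D)$. The map $f$ need not be bounded.
\item If $C$ is pointwise exact, then it is weakly acyclic and $T(C)=0$.
\end{enumerate}
\end{theorem}

The corresponding statement for $L^2$-Betti numbers underlies Gaboriau's theorem \cite{Ga}. For equivalences with bounded inverse and bounded homotopies, assertion 1 is the homotopy invariance used in \cite{LSW}. We reduce the general case to Proposition \ref{jacobi} by a variant of the classical computation of torsion from minors \cite{Tu}.

\begin{definition}
An integral complex is \emph{layered} if it is given with a finite filtration by subcomplexes spanned by subsets of the bases, such that each successive quotient is a two-term complex $a_k:P^k\to F^k$ with $a_k$ a bounded weak isomorphism. If $P^k$ and $F^k$ lie in degrees $n_k+1$ and $n_k$, we put $\tau=\sum_k(-1)^{n_k}\ln\det a_k$.
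\end{definition}

A bounded layered complex is weakly acyclic and has $T=\tau$, by the sum formula.

\begin{lemma}\label{layer}
Let $C$ be a bounded integral complex which is weakly acyclic. There are a bounded layered complex $C'$ with $T(C')=T(C)$, and pointwise equivalences $C\to C'\to C$.
\end{lemma}
\begin{proof}
Let $C$ lie in degrees $0,\dots,N$ with $N\ge1$. Suppose that it has a layered subcomplex $L$, spanned by basis elements, such that $Q=C/L$ lies in degrees $j,\dots,N$. We start with $L=0$ and $j=0$. The complex $Q$ is weakly acyclic, so $q:Q_{j+1}\to Q_j$ has dense image. If $j=N-1$, then $q$ is a weak isomorphism and we are done.

Otherwise regard $q^*$ as a bounded integral matrix $Q_j\to C_{j+1}$. Add to $C$ two copies $Q'$ and $Q''$ of the basis $Q_j$, in degrees $j+1$ and $j+2$, with
\[ d(x')=d(q^*x),\qquad d(x'')=q^*x-x' . \]
The new complex contains $C$, with quotient $-1:Q''\to Q'$. It retracts onto $C$ by $x'\mapsto q^*x$ and $x''\mapsto0$. Hence the inclusion and the retraction are pointwise equivalences, and the torsion is unchanged. Moreover $L$, $Q_j$ and $Q'$ span a subcomplex. It is layered, the new layer being the weak isomorphism $qq^*$, and its quotient lies in degrees $j+1,\dots,N$. Repeat the construction.
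\end{proof}

\begin{lemma}\label{exactlayer}
A pointwise exact integral complex $E$ has an integral contraction $s$ with $s^2=0$. If $E$ is layered, then $\tau(E)=0$.
\end{lemma}
\begin{proof}
Define $s$ by induction on the degree. For a basis element $b$, the chain $b-s(db)$ is a cycle. Choose measurably a finite chain $s(b)$ which it bounds. Replacing $s$ by $sds$ gives $s^2=0$. Then $Y=d+s:E_{\rm odd}\to E_{\rm ev}$ has the integral inverse $d+s$.

Let $P_n$ and $F_n$ be the unions of the $P^k$ and of the $F^k$ with $n_k=n$. Then $E_n=F_n\sqcup P_{n-1}$, and
\[ Y:P_{\rm ev}\sqcup F_{\rm odd}\to F_{\rm ev}\sqcup P_{\rm odd}. \]
In the block $A:P_{\rm ev}\to F_{\rm ev}$, the contraction maps $P_n$ to $F_{n+2}$. The differential maps $P_n$ to $F_n$ and respects the filtration. Order the layers by increasing $n_k$, and for fixed $n_k$ by decreasing $k$. Then $A$ is triangular, and its diagonal blocks are the $a_k$ with $n_k$ even. In the same way the block $A':P_{\rm odd}\to F_{\rm odd}$ of $Y^{-1}$ is triangular, and its diagonal blocks are the $a_k$ with $n_k$ odd. So $\tau(E)=\ell(A)-\ell(A')$, which vanishes by Proposition \ref{jacobi}.
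\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
1. By Lemma \ref{layer} we may assume that $C$ and $D$ are layered. Then $\cone f$ is layered, by the layers of $D$ followed by the shifted layers of $C$. So $T(D)-T(C)=\tau(\cone f)=0$ by Lemma \ref{exactlayer}.

2. Let $s$ be an integral contraction. By Lemma \ref{trunc}, each basis is exhausted by sets $B_k$ such that $s$ is bounded on $B_k$ and on the support of $d|B_k$. Then $ds+sd=1$ holds on $\ell^2B_k$, so every cycle in $\ell^2B_k$ is a boundary. The codimension of $\ell^2B_k$ tends to zero, so $C$ is weakly acyclic. Now apply 1 with $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ME}]
The group $H$ is $L^2$-acyclic by \cite{Ga}. Let the actions be on $(\Omega,\mu)$ and $(\Omega',\mu')$. The weak orbit equivalence identifies subsets $\Omega_0\subset\Omega$ and $\Omega'_0\subset\Omega'$ which meet all orbits. It preserves the orbit relations, and $\mu=c\mu'$ on these subsets. Let $\cR$ be the orbit relation of $G$.

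The bases $\Omega\times\{p\text{-cells of }BG\}$ and the cellular differentials of $EG$ define a bounded integral complex $C$. It has $C_O\cong C_*(EG)$ and $T(C)=\rho^{(2)}(G)$. Do the same for $H$ over $\Omega'$. Choose a Borel map $\Omega'\to\Omega'_0=\Omega_0$ which moves each point within its orbit. This turns the complex for $H$ into a bounded integral complex $D$ over $\cR$, and multiplies all traces by $c$. So $D_O\cong C_*(EH)$ and $T(D)=c\rho^{(2)}(H)$.

Both $C_O$ and $D_O$ are free resolutions of $\Z$. Choosing the images of basis elements measurably, by induction on the degree, we get an integral chain map $C\to D$ over the identity of $\Z$. It is a pointwise equivalence, so Theorem \ref{pointwise} applies.

The last assertion holds because a measure equivalence gives a weak orbit equivalence of free actions with the same index \cite[Section 2.1]{LSW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
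By virtual fibering \cite{Ag,Wi}, the group $\pi_1(M)$ arises from a free group by finitely many extensions with cyclic or finite quotient. All free actions of free groups satisfy MDC \cite{EL}, and this property passes to extensions with amenable quotient \cite[Theorem 3.1]{LSW}. So Theorem \ref{ME} applies. Finally $\rho^{(2)}(\pi_1M)=-\vol(M)/6\pi\ne0$ by \cite{LS}.
\end{proof}

\section{Nerves and relative torsion}\label{nerves}

In this section we express $\Tan(M)-\Ttop(M)$ without reference to the spectrum near zero. The use of a mapping cone for this purpose follows the theory of relative torsion \cite{BFK2}. Nerves of random nets have been used for Betti numbers in \cite{ABBG}. Connectedness of $M$ plays no role here.

Fix a free action of $\Gamma$ on $(\Omega,\mu)$ whose orbit relation $\cR$ satisfies MDC. If $\Gamma$ is infinite and sofic, take the Bernoulli shift; if it is finite, take $\Omega=\Gamma$. Bounded measurable equivariant families of operators, indexed by $\Omega$, are morphisms over the von Neumann algebra of $\cR$. Their trace is the mean of the integral over a fundamental domain. For constant families this is the $\Gamma$-trace, so the invariants of Section \ref{review} are unchanged.

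Fix $\lambda>0$, and $0<r\le1/10$ so small that balls of radius $10r$ in $X$ are strongly convex normal coordinate balls. A bound is called \emph{uniform} if it depends only on $m$, $\lambda$, $r$ and the bounds on the geometry of $X$.

\begin{lemma}\label{net}
There is a Borel family of sets $S_\omega\subset X$ with $S_{\gamma\omega}=\gamma S_\omega$, such that distinct points of $S_\omega$ have distance greater than $r$, and each point of $X$ has distance at most $r$ from $S_\omega$. It can be chosen to contain any given equivariant Borel family with this separation property.
\end{lemma}
\begin{proof}
Let $y_1,y_2,\dots$ be dense in $X$. On $(\Omega\times\Gamma y_i)/\Gamma\cong\Omega$, join $(\omega,y)$ to $(\omega,y')$ if $0<d(y,y')\le r$. This Borel graph has bounded degree, and it has no loops because the action on $\Omega$ is free. So it has a finite Borel colouring \cite{KST}. Run through the indices $i$, and for each $i$ through the colours. At each step add all points which have distance greater than $r$ from those already chosen.
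\end{proof}

Let $\cK_\omega$ be the nerve of the cover by the balls $U_x=B(x,2r)$, $x\in S_\omega$. For a simplex $\sigma$ write $U_\sigma=\bigcap_{x\in\sigma}U_x$. Each vertex lies in a uniformly bounded number of simplices.

For each $\Gamma$-orbit of pairs $(\omega,\sigma)$, choose an oriented representative which has a vertex in a fixed fundamental domain. These representatives form a basis over $\cR$. Indeed, the balls $B(x,r/2)$ are disjoint and have volume bounded below. Hence the simplices with a vertex over a set $V\subset M$ have measure at most a uniform multiple of the volume of the $r$-neighbourhood of $V$. So the simplicial chains of the $\cK_\omega$ form a bounded integral complex. Let $C^*$ be its Hilbert cochain complex.

Fix a smooth cutoff function $\chi\ge0$ which is $1$ on $[0,r]$ and supported in $[0,2r)$. Normalizing the functions $\chi(d(x,\cdot))$ gives a partition of unity $\varphi_x$. Let $H^\infty$ be the complex of forms on $X$ all of whose covariant derivatives are square integrable. Define a cochain map $W:C^*\to H^\infty$ on alternating cochains by
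\[ Wc=\sum_{x_0,\dots,x_p}c(x_0,\dots,x_p)\,\varphi_{x_0}\,d\varphi_{x_1}\wedge\dots\wedge d\varphi_{x_p}. \]
Put $P=\chi_{[0,\lambda]}(\Delta)$. Its image $A^*$ is a subcomplex of $H^\infty$ of finite von Neumann dimension. Let $w=PW:C^*\to A^*$.

\begin{lemma}\label{gap}
The map $w$ is a homotopy equivalence. Its cone has a uniformly bounded differential $\delta$ and a uniformly bounded contraction. In particular, the nonzero spectrum of $\delta^*\delta$ lies in $[c^{-1},c]$ for a uniform constant $c$.
\end{lemma}
\begin{proof}
We use Weil's double complex \cite[Sections 8 and 9]{BT}. Consider the alternating \v Cech cochains of forms $(\eta_\sigma)$ such that $\sum_\sigma\|\eta_\sigma\|^2_{C^l(U_\sigma)}<\infty$ for all $l$. By the Sobolev inequalities, the corresponding norms on global forms define the topology of $H^\infty$, with uniform constants.

The rows, augmented by $H^\infty$, are contracted by $\eta\mapsto(\sum_x\varphi_x\eta_{x\sigma})_\sigma$. The columns, augmented by $C^*$, are contracted by the radial homotopy operators of the convex sets $U_\sigma$, with centres chosen measurably and equivariantly. Both contractions are uniformly bounded for each $l$. Because we use supremum norms, it does not matter that $U_\sigma$ may be thin.

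The finite zigzag formulas now show that the inclusions of $C^*$ and of $H^\infty$ into the total complex are homotopy equivalences, with uniform bounds on all maps and homotopies. The resulting equivalence $C^*\to H^\infty$ is $W$.

Next, $d^*\Delta^{-1}(1-P)$ is a uniformly bounded homotopy between $1$ and $P$ on $H^\infty$. On $A^*$ each Sobolev norm is uniformly equivalent to the $L^2$-norm. Hence $w$, a homotopy inverse and both homotopies are uniformly bounded. This gives a uniformly bounded contraction of the cone.
\end{proof}

\begin{definition}
Let $T^{>}(X)$ be given by the formula for $\Tan(M)$, with $\theta_p(t)$ replaced by the $\Gamma$-trace $\theta_p^>(t)$ of $(1-P)e^{-t\Delta_p}$. The \emph{relative torsion} is
\[ \Rel(X)=T^>(X)-T(\cone w). \]
\end{definition}

\begin{proposition}\label{rel}
Let $j:K\to M$ be as in Definition \ref{torsions}. Then $M$ is of determinant class, the $I^p$ are weak isomorphisms of positive determinant, and
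\[ \Rel(X)=\Tan(M)-\Ttop(M). \]
\end{proposition}
\begin{proof}
The complex $C^*$ is of determinant class by \eqref{mdc}. So is $A^*$, by Lemma \ref{gap}. This means that $M$ is of determinant class, and splitting the spectrum at $\lambda$ gives
\begin{equation}\label{split}
\Tan(M)=T^>(X)+T(A^*).
\end{equation}

Subdivide $K$ so that each simplex of $\widetilde K$ has image of diameter less than $r$ in $X$. For each vertex $v$ of $\widetilde K$ choose, measurably and equivariantly, a point $\psi_\omega(v)\in S_\omega$ within distance $r$ of $j(v)$. Then $j(\tau)\subset U_{\psi_\omega(v)}$ for every simplex $\tau$ containing $v$. So $\psi_\omega:\widetilde K\to\cK_\omega$ is simplicial. It is linearly homotopic to the composition of $j$ with the map $X\to|\cK_\omega|$ defined by the partition of unity. By the nerve theorem it is a homotopy equivalence.

The induced integral chain map is bounded, because $K$ is finite. Its cone is therefore a bounded integral complex which is pointwise exact. By Theorem \ref{pointwise}.2 it is weakly acyclic with torsion zero. Write $D^*=C^*_{(2)}(\widetilde K)$. By \eqref{sum}, the $H^p(\psi^*)$ are weak isomorphisms of positive determinant, and
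\begin{equation}\label{CD}
T(C^*)+\sum_p(-1)^p\ln\det H^p(\psi^*)=T(D^*).
\end{equation}

Let $I:H^\infty\to D^*$ be integration over simplices. We claim that $IW$ and $\psi^*$ are boundedly homotopic. For a simplex $\tau$ of $\widetilde K$, let $L_\tau\subset\cK_\omega$ consist of the $\sigma$ for which $U_\sigma$ meets $j(\tau)$. This subcomplex is a cone with apex $\psi_\omega(v)$, for any vertex $v$ of $\tau$. The transposes of $IW$ and $\psi^*$ preserve the augmentation, and both send $\tau$ to a real chain in $L_\tau$. The acyclic carrier construction, using these cones, gives an equivariant measurable homotopy. It is bounded, because the $L_\tau$ have bounded size and bounded overlap. This proves the claim.

Since $P$ is homotopic to the identity, we conclude that $H^p(\psi^*)=I^p\circ H^p(w)$. The map $H^p(w)$ is an isomorphism onto $\ker\Delta_p$. This gives the assertion about $I^p$, and \eqref{CD} becomes
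\[ T(C^*)+\sum_p(-1)^p\ln\det H^p(w)=\Ttop(M). \]
By \eqref{sum} this says $T(\cone w)=\Ttop(M)-T(A^*)$. Combine with \eqref{split}.
\end{proof}

\section{Approximation by closed manifolds}\label{closed}

It remains to show that $\Rel(X)=0$. We approximate two copies of $M$ by closed manifolds. The first lemma is a version of the chopping theorem of Cheeger and Gromov \cite{CG2}. The proof uses perturbation colour by colour, as in \cite{Do}. Fix a point $o\in M$.

\begin{lemma}\label{chop}
There are $\eta>0$ and smooth functions $f_k:M\to[-2,2]$, with derivatives of each order bounded independently of $k$, such that $f_k=1$ on $B(o,k)$, $f_k=-1$ outside $B(o,k+3)$, and $|f_k|+|\nabla f_k|\ge\eta$ everywhere.
\end{lemma}
\begin{proof}
A Lipschitz function on $M$ can be smoothed by averaging its lift to $X$ against a radial kernel of small support. The result descends to $M$, and its derivatives are uniformly bounded in terms of the Lipschitz constant. In this way we get a function $f$ with values in $[-1,1]$ which is $1$ on $B(o,k+1)$ and $-1$ outside $B(o,k+2)$.

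Let $\{x_i\}$ be a maximal $r$-separated subset of the closed annulus between these two balls. The same smoothing gives bump functions $\beta_i$, equal to $1$ near $\overline B(x_i,r)$ and supported in $B(x_i,2r)$. By the Bishop--Gromov inequality the $x_i$ can be given $n$ colours, with $n$ independent of $k$, so that bump functions of the same colour have disjoint supports.

Consider a $C^\infty$-bounded family of functions $g$ on a closed Euclidean ball, and let $\epsilon>0$. The quantity
\[ \sup_{|a|\le\epsilon}\ \min\big(|g+a|+|\nabla g|\big) \]
is positive by Sard's theorem and depends continuously on $g$ in $C^1$. By the Arzel\`a--Ascoli theorem it has a positive lower bound on the family. We apply this in normal coordinates on lifts of the balls $\overline B(x_i,r)$ to $X$.

In step $l=1,\dots,n$, add to $f$ the functions $a_i\beta_i$ for all $x_i$ of colour $l$. Choose $|a_i|\le\epsilon_l$ so that $|f|+|\nabla f|\ge\eta_l$ on $\overline B(x_i,r)$. Here $\eta_l>0$ depends on $\epsilon_l$ but not on $i$ or $k$. Take $\epsilon_l$ so small that step $l$ changes $f$ in $C^1$ by at most $2^{-l-1}\min(1,\eta_1,\dots,\eta_{l-1})$. At the end we have $|f|+|\nabla f|\ge\frac12\min\eta_l$ on the annulus, and $|f|\ge\frac12$ elsewhere.
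\end{proof}

Define
\[ X_k=\{(x,t)\in X\times\R\mid t^2=f_k(x)\},\qquad N_k=\Gamma\backslash X_k, \]
with the induced metrics. Then $N_k$ is a closed manifold. Along $X_k$ the gradient of $t^2-f_k$ has squared length $4f_k+|\nabla f_k|^2$, which is bounded below independently of $k$. By the implicit function theorem, the $X_k$ have bounded geometry and tubular neighbourhoods of fixed width, with constants independent of $k$. In particular, the part of $N_k$ above a set $V\subset M$ has volume at most a fixed multiple of the volume of the $1$-neighbourhood of $V$.

Put $X_\infty=X\sqcup X$. The parts of $X_k$ and $X_\infty$ above $B(o,k)$ are equivariantly isometric, and we identify them. The volumes of the $N_k$ are bounded. Moreover, for each fixed $L$,
\begin{equation}\label{small}
\text{the volume of $N_k$ and of $M$ above }M\setminus B(o,k-L)\text{ tends to }0 .
\end{equation}

We now use one $r$ for all these manifolds, and a number $\lambda$ which is not an eigenvalue of $\Delta$ on $X$. Choose nets on $X$. By Lemma \ref{net} we can choose nets on $X_k$ which agree with those on $X_\infty$ above $B(o,k-2)$.

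\begin{proposition}\label{cont}
$\lim_{k\to\infty}\Rel(X_k)=2\Rel(X)$.
\end{proposition}
\begin{proof}
For each $k$, place the forms on $X_k$ and on $X_\infty$ in one Hilbert module, by identifying forms supported in the common part. Do the same for the cochains of the nerves, and extend all operators by zero. Write $a_k\approx a_\infty$ if $\|a_k-a_\infty\|_2\to0$.

The simplicial differentials and the maps $W$ are uniformly bounded, and they agree on all simplices above $B(o,k-3)$. By \eqref{small} their differences have rank tending to zero. So $d_{C,k}\approx d_{C,\infty}$ and $W_k\approx W_\infty$.

Let $\mathcal D=d+d^*$ on forms. Let $\phi$ be a Schwartz function whose Fourier transform is supported in $[-L,L]$. By finite propagation speed, the kernel $\phi(\mathcal D)(x,\cdot)$ depends only on the ball of radius $L$ about $x$. By bounded geometry its $L^2$-norm is uniformly bounded \cite{CGT}. So \eqref{small} gives
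\begin{equation}\label{HS}
\phi(\mathcal D_k)\approx\phi(\mathcal D_\infty).
\end{equation}
The traces of $(1+\Delta_k)^{-m}$ are bounded independently of $k$. By density, \eqref{HS} therefore holds for all Schwartz functions and all continuous functions of compact support.

It also holds for $\phi(x)=x^i\chi_{[0,\lambda]}(x^2)$. To see this, choose continuous functions $\phi'$ and $\phi''$ of compact support with $|\phi-\phi'|\le\phi''$, where $\phi''$ has fixed height and is supported near $\pm\sqrt\lambda$. Then
\[ \limsup_k\|(\phi-\phi')(\mathcal D_k)\|_2\le\|\phi''(\mathcal D_\infty)\|_2 . \]
The right side is arbitrarily small, because $\lambda$ is not an eigenvalue. Thus $P_k\approx P_\infty$ and $dP_k\approx dP_\infty$.

It follows that $\dim A^p_k$ converges to $\dim A^p_\infty$, and that $\theta^>_{p,k}(t)$ converges to $\theta^>_{p,\infty}(t)$ for each $t$. For $t\ge1$ these functions are bounded by a fixed multiple of $e^{-\lambda t}$. For $t\le1$, \eqref{heat} gives
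\[ \theta^>_{p,k}(t)=\sum_{i=0}^m t^{(i-m)/2}\int_{N_k}\alpha_{p,i}\ -\ \dim A^p_k+O(t^{1/2}), \]
with an error bound independent of $k$. The integrals of the $\alpha_{p,i}$ converge by locality and \eqref{small}. The small time term in $T^>$ is a fixed linear combination of the coefficients in this expansion, plus the integral of the error against $dt/t$. Dominated convergence gives $T^>(X_k)\to T^>(X_\infty)=2T^>(X)$.

Finally, the differential of the cone is
\[ \delta_k=\begin{pmatrix}d_{C,k}&0\\ P_kW_k&-dP_k\end{pmatrix}. \]
We have shown that $\delta_k\approx\delta_\infty$. Both $\|\delta_k\|$ and $\|\delta_k\|_2$ are bounded. So in each degree the trace of every positive power of $\delta_k^*\delta_k$ converges to the corresponding trace for $\delta_\infty$. By Lemma \ref{gap} the nonzero spectra lie in one interval $[c^{-1},c]$. Approximating $(\ln x)/x$ by polynomials on this interval gives $\ln\det\delta^p_k\to\ln\det\delta^p_\infty$. Hence $T(\cone w_k)\to2T(\cone w)$.
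\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{rel} to the closed manifold $N_k$ with a smooth triangulation. Together with Theorem \ref{CM} it gives $\Rel(X_k)=0$. Hence $\Rel(X)=0$ by Proposition \ref{cont}. Proposition \ref{rel}, applied to $M$, now shows that $M$ is of determinant class and that $\Tan(M)=\Ttop(M)$.
\end{proof}

\end{document}
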